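# Niceness obstructs conic lifts: limits of hyperbolic programming and a five-dimensional counterexample to the Helton–Nie conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We exhibit a closed convex semialgebraic set in $\mathbb R^5$ that is not a projection of a slice of any hyperbolicity cone. Hyperbolic programming therefore cannot represent all convex semialgebraic sets, and the Helton–Nie conjecture already fails in dimension five. We determine exactly which cones of nonnegative polynomials, moment cones and bipartite separable cones have hyperbolic lifts. The obstruction is niceness, also called facial dual completeness. Outside Hilbert's cases, the moment cone has no lift to any nice cone, semialgebraic or not. In contrast, every pointed closed convex semialgebraic cone is a projection of a facially exposed one.

## 1. Introduction

All vector spaces are finite-dimensional. A closed convex cone $K$ is **nice** if $K^*+F^\perp$ is closed for every face $F$. Equivalently, $F^*=K^*+F^\perp$ for every face $F$.

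A convex set $C$ has a **$K$-lift** if $C=\pi(K\cap L)$ for an affine subspace $L$ and an affine map $\pi$. We call the lift semidefinite, hyperbolic or nice when $K$ is a positive semidefinite cone, a hyperbolicity cone or a nice cone. Each of these classes of cones is contained in the next. The sets with lifts in a given class are the sets over which the corresponding conic programs can optimize.

Let $P_{n,2d}$ be the cone of nonnegative polynomials on $\mathbb R^n$ of degree at most $2d$, and let $M_{n,2d}=P_{n,2d}^*$ be the moment cone. *Hilbert's cases* are $n=1$, $d=1$ and $(n,2d)=(2,4)$. In these cases every element of $P_{n,2d}$ is a sum of squares, so both cones have semidefinite lifts. Let $\mathrm{Sep}_{m,n}$ be the convex cone generated by the matrices $uu^*\otimes vv^*$, with $u\in\mathbb C^m$ and $v\in\mathbb C^n$.

### Previous results

**Facial structure.** Pataki [17] proved that nice cones are facially exposed and conjectured the converse. Roshchina [18] proved the converse in dimension three and disproved it in dimension four. Roshchina and Tunçel [19] gave tangential conditions for niceness. Lourenço, Roshchina and Saunderson [12] proved that hyperbolicity cones are amenable, which implies that they are nice [11]. These properties are not preserved by projections, so their failure does not by itself exclude a lift.

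**Semidefinite lifts.** Nemirovski [14] asked whether every convex semialgebraic set has a semidefinite lift, and Helton and Nie [9] conjectured that it does. Scheiderer proved this in the plane [23] and disproved it in general [22]. He showed that $P_{n,2d}$ and $M_{n,2d}$ have semidefinite lifts only in Hilbert's cases. Fawzi [6] proved that $\mathrm{Sep}_{m,n}$ has none when $m,n\ge2$ and $mn>6$. Bodirsky, Kummer and Thom [3] proved the same for copositive matrices of size at least five. The examples in [22] and [3] reach dimension 14. I know of no earlier example with dimension close to five.

**Hyperbolic lifts.** A recent preprint of OpenAI [16] constructs a hyperbolicity cone with no semidefinite lift, using an obstruction related to Scheiderer's. The results just listed therefore do not settle the question for hyperbolic lifts. The facial obstructions of Fawzi [5], Averkov [1] and Saunderson [20] apply to products of cones whose chains of faces have bounded length. The papers [4, 15] study hyperbolic certificates for individual polynomials. To my knowledge, no convex semialgebraic set was known to lack a hyperbolic lift.

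### New results

**Theorem A.** *The closed convex semialgebraic set*
$$
E=\bigl\{(q_0,q_1,q_2,q_3,\sigma)\in\mathbb R^5:\ x^4+q_3x^3+q_2x^2+q_1x+q_0\ \ge\ \max(x-\sigma,0)^4\ \text{ for all }x\in\mathbb R\bigr\}
$$
*has no hyperbolic lift. In particular, it has no semidefinite lift. The same holds for its intersection with any sufficiently large box.*

**Theorem B.** *The cone $M_{n,2d}$ has a nice lift if and only if $(n,2d)$ is one of Hilbert's cases.*

Theorem B makes no algebraic or regularity assumption on the nice cone. It also excludes lifts over finite products of hyperbolicity cones, $p$-norm cones, three-dimensional power cones and exponential cones (Corollary 5.2).

**Theorem C.**

1. *The cone $P_{n,2d}$ has a hyperbolic lift if and only if $(n,2d)$ is one of Hilbert's cases.*
2. *For $m,n\ge2$, the cone $\mathrm{Sep}_{m,n}$ has a hyperbolic lift if and only if $mn\le6$. When $mn>6$, it has no lift to any nice semialgebraic cone.*

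Facial exposedness gives no comparable obstruction.

**Theorem D.** *Every pointed closed convex semialgebraic cone in $\mathbb R^n$ is a linear image of a facially exposed closed convex semialgebraic cone of dimension at most $n(n+1)/2$.*

Applying Theorems B and D to $M_{2,6}$ gives a facially exposed semialgebraic cone that is not a projection of a slice of any nice cone. Thus Pataki's conjecture fails even when arbitrarily many auxiliary variables are allowed.

The idea of choosing a section of a lift and examining it at a generic point comes from Scheiderer [22] and Fawzi [6]. We combine it with an extension property of nice cones, which replaces their use of sums of squares. Niceness was used for a different purpose in the theory of lifts in [8, Corollary 1].

## 2. Preliminaries and the extension property

A homogeneous polynomial $p$ is *hyperbolic* with respect to $e$ if $p(e)>0$ and $\lambda\mapsto p(\lambda e-x)$ has only real roots for every $x$. Its *hyperbolicity cone* consists of the $x$ for which all these roots are nonnegative. We allow constant $p$, whose cone is the whole space. We use four published facts.

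* **(H1)** Hyperbolicity cones are closed, convex and semialgebraic. Their products, and their sections by linear subspaces meeting the interior, are hyperbolicity cones [7].
* **(H2)** Hyperbolicity cones are nice ([12, Theorem 1.1] and [11, Proposition 13]).
* **(H3)** A face of a hyperbolicity cone is a hyperbolicity cone in its span [12].
* **(H4)** If $K$ is a hyperbolicity cone and $v\in K$, then the tangent cone $\operatorname{cl}(K+\mathbb Rv)$ is a hyperbolicity cone [21, Theorem 5.9].

We also use the Tarski–Seidenberg theorem, and the fact that a semialgebraic map on an open set is smooth outside the zero set of a nonzero polynomial [2].

**Lemma 2.1.** *Let $C=\pi(D)$, where $D=K\cap L$ and $K$ is nice. Let $f$ be an affine function that is nonnegative on a nonempty face $F$ of $C$. Then there is an affine function $b$ such that $b\ge0$ on $D$ and $b=f\circ\pi$ on $D\cap\pi^{-1}(F)$.*

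*Proof.* The set $G=D\cap\pi^{-1}(F)$ is a face of $D$. Choose $z_0\in\operatorname{ri}G$, and let $J$ be the face of $K$ with $z_0\in\operatorname{ri}J$. Then $J\cap L$ is a face of $D$ with $z_0$ in its relative interior. Hence $G=J\cap L$.

The conic program $\mu=\inf\{f(\pi z):z\in J\cap L\}$ has finite value $\mu\ge0$, and $L$ meets $\operatorname{ri}J$. Strong duality gives $y\in J^*$ with
$$f(\pi z)-\mu=\langle y,z\rangle\qquad(z\in L).$$
By niceness, $y=y_1+y_2$ with $y_1\in K^*$ and $y_2\in J^\perp$. Take $b(z)=\mu+\langle y_1,z\rangle$. ∎

Given a map $\nu$ with values in $C$, define its **selection** $A$ by letting $A(x)$ be the point of least norm in $D\cap\pi^{-1}(\nu(x))$. If $K$ and $\nu$ are semialgebraic, so is $A$. The function $b$ in Lemma 2.1 satisfies
$$
b\circ A\ge0\ \text{ everywhere},\qquad b\circ A=f\circ\nu\ \text{ on }\nu^{-1}(F).\tag{1}
$$

The selection does not depend on $F$ or $f$. In each non-existence proof we first find a place where $A$ is regular. We then choose $F$ and $f$ so that (1) is impossible there.

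## 3. Dimension five and nonnegative polynomials

**Lemma 3.1.** *If a nonempty compact convex set $C$ has a hyperbolic lift, then it has one with $K\cap L$ compact.*

*Proof.* Choose a hyperbolic lift whose ambient space has least dimension, and put $D=K\cap L$. Then $L$ meets $\operatorname{int}K$. Otherwise $D$ would lie in a proper face of $K$, and (H3) would give a smaller lift.

Suppose that $D$ is unbounded, and let $v\ne0$ be a recession direction of $D$. Then $v\in K$ and $v$ is parallel to $L$. Since $C$ is bounded, $\pi$ is constant in the direction $v$.

By (H4), $K'=\operatorname{cl}(K+\mathbb Rv)$ is a hyperbolicity cone. Since $L$ meets the interior of $K+\mathbb Rv$,
$$K'\cap L=\operatorname{cl}\bigl((K+\mathbb Rv)\cap L\bigr)=\operatorname{cl}(D+\mathbb Rv).$$
As $C$ is closed, $\pi(K'\cap L)=C$.

Now $K'$, $L$ and $\pi$ are invariant under translation by $\mathbb Rv$. Any linear hyperplane complementary to $v$ meets $\operatorname{int}K'$. Restricting to it gives a smaller hyperbolic lift by (H1), a contradiction. ∎

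Let $T=\{(s,t):0\le t\le s\le1\}$.

**Proposition 3.2.** *Let $C$ be a closed convex set and $\nu:T\to C$ a bounded semialgebraic map. Suppose that for every $a\in(0,1)$ there are a face $F_a$ of $C$ and an affine function $f_a$, nonnegative on $F_a$, such that:*

1. *$F_a$ contains $\nu(a,t)$ and $\nu(s,a)$ whenever $0\le t\le a\le s\le1$;*
2. *$f_a(\nu(a,t))=0$ for $0\le t\le a$;*
3. *$f_a(\nu(a+z,a))/z^2\to\infty$ as $z\downarrow0$.*

*Then $C$ has no hyperbolic lift.*

*Proof.* Suppose that it has one. Intersect $C$ and the faces $F_a$ with a box containing $\nu(T)$. This preserves the hypotheses. It also preserves the existence of a hyperbolic lift, because we can multiply $K$ by an orthant.

By Lemma 3.1, we may then assume that $K\cap L$ is compact. The selection $A$ of $\nu$ is semialgebraic, and its coordinates are bounded in absolute value by some $M$. Put
$$u(t,z)=A(t+z,t),\qquad 0<t,z<\tfrac12 .$$

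There is a nonzero polynomial $r(t,z)$ outside whose zero set $u$ is smooth and the sign of every $\partial_t^3u_i$ is locally constant. After dividing by a power of $z$, we may assume $r(t,0)\not\equiv0$. Choose $a\in(0,\frac12)$ with $r(a,0)\ne0$. For small $h>0$, the polynomial $r$ has no zero in
$$[a-3h,a+3h]\times(0,h).$$
On this rectangle, each $\partial_t^2u_i$ is monotone in $t$.

Fix $z\in(0,h)$. By the mean value theorem for second differences, each of the intervals $[a-3h,a-h]$ and $[a+h,a+3h]$ contains a point where $|\partial_t^2u_i|\le4M/h^2$. Monotonicity gives
$$|\partial_t^2u_i(t,z)|\le4M/h^2\qquad(|t-a|\le h,\ 0<z<h).\tag{2}$$

By (H2), we may apply Lemma 2.1 to $F_a$ and $f_a$. Put $\varphi_z(t)=b(u(t,z))$. By (1), this function is nonnegative, and
$$\varphi_z(a-z)=f_a(\nu(a,a-z))=0 .$$
Hence $\varphi_z'(a-z)=0$. Taylor's theorem and (2) give $\varphi_z(a)\le cz^2$, with $c$ independent of $z$. But (1) also gives $\varphi_z(a)=f_a(\nu(a+z,a))$. This contradicts hypothesis 3. ∎

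### Proof of Theorem A

Write points of $\mathbb R^5$ as pairs $(q,\sigma)$, where $q$ is a monic quartic. The set $E$ is closed and convex because $\sigma\mapsto\max(x-\sigma,0)^4$ is continuous and convex for each $x$. It is semialgebraic by Tarski–Seidenberg. Define
$$\nu(s,t)=\bigl((x-s)^2(x-t)^2,\ s\bigr).$$
This point lies in $E$, since $x>s\ge t$ implies $x-t\ge x-s>0$.

The affine function $q(a)$ is nonnegative on $E$, so
$$F_a=\{(q,\sigma)\in E:q(a)=0\}$$
is a face. It contains $\nu(a,t)$ and $\nu(s,a)$. On $F_a$ we have $\max(a-\sigma,0)=0$, so $f_a=\sigma-a$ is nonnegative there. Finally,
$$f_a(\nu(a,t))=0,\qquad f_a(\nu(a+z,a))=z.$$
Proposition 3.2 applies to $E$ and to its intersection with any box containing $\nu(T)$. ∎

### Proof of Theorem C(1)

For $(s,t)\in T$ and all real $x,v$, we have
$$(x-s)^2(x-t)^2+(s-t)^{1/3}(s-x)v^2+|v|^3\ge0.\tag{3}$$
This is clear if $x\le s$. If $x>s$, put $\kappa=(s-t)^{1/3}(x-s)$. Then $\kappa^3\le(x-s)^2(x-t)^2$ and $\kappa v^2\le\kappa^3+|v|^3$, which proves (3).

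If $n\ge2$ and $d\ge3$, let $\nu(s,t)$ be the following polynomial in $x,y$:
$$(x-s)^2(x-t)^2+(s-t)^{1/3}(s-x)y^4+y^6 .$$
It is nonnegative by (3) with $v=y^2$.

If $n\ge3$ and $d=2$, let $\nu(s,t)$ be the following quartic in $x,y,v$:
$$(x-s)^2(x-t)^2+(s-t)^{1/3}(s-x)v^2+v^2y^2+v^4+(v-y^2)^2 .$$
It is nonnegative by (3), because
$$|v|^3\le v^2y^2+v^2|v-y^2|\le v^2y^2+v^4+(v-y^2)^2.$$

These two constructions cover all pairs outside Hilbert's cases. Put $\gamma_a(y)=(a,y,0,\dots,0)$ in the first case and $\gamma_a(y)=(a,y,y^2,0,\dots,0)$ in the second. The set
$$F_a=\{p\in P_{n,2d}:p(\gamma_a(y))=O(y^4)\text{ as }y\to0\}$$
is a face, since a sum of nonnegative functions is $O(y^4)$ only if each summand is. Let $f_a(p)$ be the coefficient of $y^4$ in $p\circ\gamma_a$. This linear functional is nonnegative on $F_a$.

In both cases,
$$\nu(s,t)(\gamma_a(y))=(a-s)^2(a-t)^2+(s-t)^{1/3}(s-a)y^4+O(y^6).$$
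Thus $F_a$ contains $\nu(a,t)$ and $\nu(s,a)$, with $f_a(\nu(a,t))=0$ and $f_a(\nu(a+z,a))=z^{4/3}$. Proposition 3.2 applies. ∎

## 4. Separable states: proof of Theorem C(2)

For $mn\le6$, a positive semidefinite matrix is separable exactly when its partial transpose is positive semidefinite [10]. This gives a semidefinite lift.

For $mn>6$, one of $\mathrm{Sep}_{3,3}$ and $\mathrm{Sep}_{2,4}$ is a linear image of $\mathrm{Sep}_{m,n}$. It suffices to treat these two cones. Suppose that one of them has a lift to a nice semialgebraic cone.

Index coordinates from zero, and let $\nu(u,v)=uu^*\otimes vv^*$ on the affine chart $u_0=v_0=1$. Its selection $A$ is smooth near some point. Translations of the chart are induced by linear automorphisms of the separable cone, so we may assume that this point is the origin.

Linear functionals on the cone correspond to real-valued polynomials that are linear in each of $u,\bar u,v,\bar v$. A nonnegative such polynomial $g$ exposes the face generated by its zeros.

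In each case we choose $g$ and a functional $f$ that is nonnegative on those zeros and restricts to a quadratic form on the chart. By (1), $b\circ A$ is then nonnegative, smooth near the origin and zero there. Its quadratic Taylor term $q$ is a positive semidefinite real quadratic form. Moreover, $q=f$ on the velocity at the origin of every smooth curve in $\{g=0\}$.

**The case $3\times3$.** Take
$$g=|u_1v_2-u_2v_1|^2,\qquad f=|u_1v_0|^2+|u_0v_2|^2+2\operatorname{Re}(u_2v_0\overline{u_0v_1}).$$
If $g=0$, then $|u_2v_1|=|u_1v_2|$, so $f\ge0$. In the chart, $\{g=0\}$ is a cone, so $q=f$ on it.

In particular, $q$ vanishes on the complex $u_2$-axis and $v_1$-axis. Being positive semidefinite, it depends only on $(u_1,v_2)$. But the points
$$(u_1,u_2,v_1,v_2)=(1,1,1,1)\quad\text{and}\quad(1,i,-i,1)$$
both satisfy $g=0$, and $f$ takes the values $4$ and $0$ at them. This is a contradiction.

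**The case $2\times4$.** Take
$$g=|u_0v_1-u_1v_2|^2+|\bar u_0v_1-\bar u_1v_3|^2,$$
$$f=|u_1v_0|^2+|u_0v_2|^2-2\operatorname{Re}(u_1v_3\overline{u_0v_0}).$$
If $g=0$, then $|u_1v_3|=|u_1v_2|$, so $f\ge0$. Whenever $\alpha\beta=\bar\alpha\gamma$, the curve
$$(u_1,v_1,v_2,v_3)=(\tau\alpha,\tau^2\alpha\beta,\tau\beta,\tau\gamma),\qquad\tau\in\mathbb R,$$
lies in $\{g=0\}$. For such triples,
$$q(\alpha,0,\beta,\gamma)=|\alpha|^2+|\beta|^2-2\operatorname{Re}(\alpha\gamma).$$

Taking $\alpha=\beta=0$ shows that $q$ vanishes on the $v_3$-axis, so it does not depend on $v_3$. Taking $(\alpha,\beta,\gamma)=(e^{i\theta},1,e^{2i\theta})$ then gives
$$q(e^{i\theta},0,1,0)=2-2\cos3\theta .$$
The left side is a trigonometric polynomial of degree at most two, a contradiction. ∎

## 5. Arbitrary nice cones

For a general nice cone, we cannot assume that the selection is differentiable anywhere. We instead place it inside a $C^2$ family of subspaces, while preserving its linear relations along certain lines.

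We say that $k+1$ concurrent lines in $\mathbb R^k$ are *in general position* if any $k$ of their directions are linearly independent.

**Lemma 5.1.** *Let $k\ge2$, and let $A:\mathbb R^k\to\mathbb R^N$ be continuous at every point of a dense $G_\delta$ set $\Gamma$. There exist a point $a\in\Gamma$, lines $\ell_0,\dots,\ell_k$ through $a$ in general position, a neighbourhood $U$ of $a$, and a $C^2$ family $\Pi(x)$, $x\in U$, of orthogonal projections such that:*

1. *$\Pi(x)A(x)=A(x)$ for $x\in\Gamma\cap U$;*
2. *$\operatorname{ran}\Pi(x)\subseteq\operatorname{span}A(\ell_j)$ for $x\in\ell_j\cap U$ and every $j$.*

We first deduce the theorem.

### Proof of Theorem B

Suppose that $(n,2d)$ is not one of Hilbert's cases and that $M_{n,2d}$ has a nice lift. Put $k=2$ if $d\ge3$, and $k=3$ if $d=2$. Then $k\le n$. For $x\in\mathbb R^k$, let $\nu(x)\in M_{n,2d}$ be evaluation at $(x,0)$. Let $A$ be its selection.

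If $x_j\to x$, then every cluster point of $A(x_j)$ lies in the fibre over $\nu(x)$. Hence $\|A\|$ is lower semicontinuous. Being finite, it is continuous at every point of a dense $G_\delta$ set $\Gamma$. The point of least norm in a fibre is unique, so $A$ is also continuous at every point of $\Gamma$.

Append a constant coordinate $1$ to $A$, so that affine functions of $A$ become linear. Apply Lemma 5.1. Affine coordinate changes induce automorphisms of $M_{n,2d}$. We may therefore assume that $a=0$ and that the lines are the coordinate axes and the diagonal $\mathbb R(1,\dots,1)$.

Their union $Z$ is the zero set of the form
$$
g=\begin{cases}x_1^2x_2^2(x_1-x_2)^2,&k=2,\\[2pt]
(x_1x_2-x_1x_3)^2+(x_1x_2-x_2x_3)^2,&k=3.\end{cases}
$$
Note that $x_1x_2\ge0$ on $Z$.

After homogenization, $M_{n,2d}$ is the convex cone generated by evaluations of forms of degree $2d$ at points $(x_0,\dots,x_n)$. The form
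$$g\cdot(x_0^2+\dots+x_n^2)^{d-(\deg g)/2}$$
exposes the face $F$ generated by the points with $(x_1,\dots,x_k)\in Z$. The functional $f$ defined by the form $x_0^{2d-2}x_1x_2$ is nonnegative on $F$.

Apply Lemma 2.1, and let the vector $h$ represent $b-f\circ\pi$. By (1),
$$x_1x_2+\langle h,A(x)\rangle\ge0\quad(x\in\mathbb R^k),\qquad\langle h,A(x)\rangle=0\quad(x\in Z).\tag{4}$$

By Lemma 5.1(2), the $C^2$ map $x\mapsto\Pi(x)h$ vanishes on $Z\cap U$. Since the lines span $\mathbb R^k$, its derivative at the origin is zero. Thus
$$\Pi(x)h=Q(x)+o(\|x\|^2),$$
where $Q$ is a vector-valued quadratic form vanishing on $Z$.

For $x\in\Gamma\cap U$, Lemma 5.1(1) and the continuity of $A$ at $0$ give
$$\langle h,A(x)\rangle=\langle\Pi(x)h,A(x)\rangle=\langle Q(x),A(0)\rangle+o(\|x\|^2).$$
Since $\Gamma$ is dense, (4) shows that the quadratic form $x_1x_2+\langle Q(x),A(0)\rangle$ is positive semidefinite. It vanishes on every coordinate axis, so it is zero. But it equals $1$ at $(1,\dots,1)$, a contradiction. ∎

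### Proof of Lemma 5.1

We first construct a continuous family of subspaces by a Baire category argument. We then smooth it by averaging along lines.

Identify the manifold of oriented lines with $\{(\xi,y):\xi\in S^{k-1},\ y\in\xi^\perp\}$. Write $\ell(x,\xi)$ for the line through $x$ with direction $\xi$. Call a line $\ell$ *good* if $\Gamma\cap\ell$ is dense in $\ell$. For a good line, put
$$V(\ell)=\operatorname{span}A(\Gamma\cap\ell).$$

For every $x$, the line $\ell(x,\xi)$ is good for a dense set of directions $\xi$. To see this, write $\Gamma=\bigcap_jO_j$ with each $O_j$ open and dense. For each $j$ and each open interval $J$ with rational endpoints, the set
$$\{\xi:(x+J\xi)\cap O_j\neq\emptyset\}$$
is open and dense in the sphere. Apply Baire's theorem first on the sphere and then on the line.

Call a triple $(U,\Omega,S)$ *admissible* if the following hold:

* $U$ is a nonempty open subset of $\mathbb R^k$, and $\Omega$ is an open set of lines whose union contains $U$.
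* $S$ is a continuous family of positive semidefinite $N\times N$ matrices of constant rank on $U$.
* $A(x)\in\operatorname{ran}S(x)$ for $x\in\Gamma\cap U$.
* $\operatorname{ran}S(x)\subseteq V(\ell)$ whenever $\ell\in\Omega$ is good and $x\in\ell\cap U$.

**Step 1: an admissible triple exists.** A family of subspaces $W(p)$ is *lower semicontinuous* if, whenever $p_j\to p$, every vector of $W(p)$ is a limit of vectors in $W(p_j)$. The set where such a family has maximal dimension is open, and the family is continuous there.

The family $V$ is lower semicontinuous on the set of good lines. Indeed, if good lines $\ell_j$ converge to a good line $\ell$, then every $x\in\Gamma\cap\ell$ is a limit of points $x_j\in\Gamma\cap\ell_j$, and $A(x_j)\to A(x)$. Hence there is a nonempty open set $\Omega$ of lines such that $V$ is continuous on the good lines in $\Omega$.

For $x$ in the open set covered by $\Omega$, put
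$$W(x)=\sum\{V(\ell)^\perp:\ \ell\in\Omega\text{ is good and }x\in\ell\}.$$
This family is also lower semicontinuous. If $x_j\to x$, then any good line in $\Omega$ through $x$ is a limit of good lines through $x_j$, and $V^\perp$ is continuous along that sequence.

Thus $W$ is continuous and of constant dimension on some nonempty open set $U$. Take $S(x)$ to be the orthogonal projection onto $W(x)^\perp$. The resulting triple is admissible.

**Step 2: constructing a new triple.** For a symmetric matrix $G$, let $e_j(G)$ be the $j$th elementary symmetric function of its eigenvalues. Put
$$\Theta_r(G)=\sum_{j=0}^r(-1)^je_{r-j}(G)\,G^j .$$
This is polynomial in the entries of $G$. If $G$ is positive semidefinite of rank $r$, then $\Theta_r(G)$ is the orthogonal projection onto $\ker G$ multiplied by the positive number $e_r(G)$.

Let $(U,\Omega,S)$ be admissible. Choose a nonzero $\chi\in C_c^\infty(U)$ with $\chi\ge0$, and put
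$$G(\ell)=\int_\ell\chi S .$$
This is a bounded continuous family of positive semidefinite matrices, with
$$\operatorname{ran}G(\ell)=\sum_{x\in\ell,\ \chi(x)>0}\operatorname{ran}S(x).$$

Among the lines in $\Omega$ that meet $\{\chi>0\}$, those on which $G$ has maximal rank $r$ form a nonempty open set. Choose a nonzero smooth function $\omega\ge0$ with compact support in that set. Put $\Omega'=\{\omega>0\}$ and
$$B(x)=\int_{S^{k-1}}\bigl(\omega\,\Theta_r(G)\bigr)(\ell(x,\xi))\,d\xi .$$
Then $B$ is continuous and positive semidefinite, with
$$\ker B(x)=\bigcap_{\ell\in\Omega',\ x\in\ell}\operatorname{ran}G(\ell).$$

Consider the nonempty open set of points in $\{\chi>0\}$ that lie on a line of $\Omega'$. Let $U'$ be its open subset where $B$ has maximal rank $r'$. Put $S'=\Theta_{r'}(B)$ on $U'$, so that $\operatorname{ran}S'=\ker B$.

For $x\in U'$ and $\ell\in\Omega'$ through $x$, we have
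$$\operatorname{ran}S(x)\subseteq\operatorname{ran}S'(x)\subseteq\operatorname{ran}G(\ell).$$
If $\ell$ is good, then $\operatorname{ran}G(\ell)\subseteq V(\ell)$. Hence $(U',\Omega',S')$ is admissible.

**Step 3: the construction gains one Sobolev derivative.** We claim that if $S\in H^\sigma_{\rm loc}(U)$ with $\sigma\ge0$, then $S'\in H^{\sigma+1}_{\rm loc}(U')$.

For a function $v$ on lines, put
$$\|v\|_s^2=\int_{S^{k-1}}\|v(\xi,\cdot)\|_{H^s(\xi^\perp)}^2\,d\xi .$$
Let $Ru(\ell)=\int_\ell u$ be the X-ray transform. We use its standard smoothing estimate (compare [13, §II.5]). For fixed $\psi\in C_c^\infty(\mathbb R^k)$, real $s$ and continuous $u\in H^s$,
$$\|R(\psi u)\|_{s+1/2}\le c\,\|u\|_{H^s}.\tag{5}$$
Indeed, by the Fourier slice theorem, the square of the left side is a constant multiple of
$$\int_{\mathbb R^k}|\widehat{\psi u}(\eta)|^2(1+|\eta|^2)^{s+1/2}|\eta|^{-1}\,d\eta .$$
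For $|\eta|\ge1$, use the boundedness of multiplication by $\psi$ on $H^s$. For $|\eta|\le1$, use $|\widehat{\psi u}(\eta)|\le c\|u\|_{H^s}$ and the local integrability of $|\eta|^{-1}$, which holds because $k\ge2$.

We also use the product estimate [24, Lemma A.8]:
$$\|vw\|_{H^s}\le c\bigl(\|v\|_\infty\|w\|_{H^s}+\|w\|_\infty\|v\|_{H^s}\bigr)\qquad(s\ge0).\tag{6}$$

We work entrywise. By (5), $\|G\|_{\sigma+1/2}<\infty$. Since $G$ is bounded, applying (6) on each $\xi^\perp$ shows that $v=\omega\Theta_r(G)$ satisfies $\|v\|_{\sigma+1/2}<\infty$.

For any cutoff $\psi$ and test function $u$, Fubini's theorem and (5) give
$$\Bigl|\int\psi Bu\Bigr|=\Bigl|\int v\,R(\psi u)\Bigr|\le\|v\|_{\sigma+1/2}\,\|R(\psi u)\|_{-\sigma-1/2}\le c\,\|u\|_{H^{-\sigma-1}} .$$
Thus $B\in H^{\sigma+1}_{\rm loc}$. Since $B$ is bounded, (6) gives $S'\in H^{\sigma+1}_{\rm loc}$, as claimed.

**Step 4: conclusion.** Start with the triple from Step 1 and $\sigma=0$. Repeat Step 2 until $\sigma>2+k/2$. By Sobolev embedding, we obtain an admissible triple $(U,\Omega,S)$ with $S$ of class $C^2$. Since $S$ has constant rank, the orthogonal projection $\Pi$ onto its range is also $C^2$.

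Choose $a\in\Gamma\cap U$. The directions of good lines in $\Omega$ through $a$ are dense in a nonempty open subset of the sphere. We can therefore choose $k+1$ of these lines in general position. Admissibility gives both assertions of the lemma. ∎

**Corollary 5.2.** *Outside Hilbert's cases, $M_{n,2d}$ has no lift to a finite product of hyperbolicity cones, $p$-norm cones, three-dimensional power cones and exponential cones.*

*Proof.* Products of nice cones are nice, and lifts compose. It is therefore enough to give each factor a nice lift.

Hyperbolicity cones, including polyhedral cones, are nice by (H2). The remaining $p$-norm cones and the power cones have only rays as proper nonzero faces. They are nice because $K^*+F^\perp$ is always closed when $\dim F\le1$.

The exponential cone has a planar base whose boundary contains exactly one maximal segment. Join the endpoints of this segment to a boundary point off the segment. This cuts the base into three facially exposed pieces. The cones over these pieces are nice by [18, Theorem 1]. The exponential cone is their sum, and hence a linear image of their product. ∎

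## 6. Facially exposed lifts: proof of Theorem D

Let $C\subseteq\mathbb R^n$ be a pointed closed convex semialgebraic cone. Choose $u$ with $\langle u,x\rangle\ge\|x\|$ for all $x\in C$. We work with symmetric $n\times n$ matrices and the Frobenius norm.

For $0<t\le1$, put
$$D_t=\{X\succeq0:\ X(u+w)\in C\text{ whenever }\|w\|\le t\}.$$
These closed convex cones increase as $t$ decreases. Each contains $xx^{\mathsf T}$ for every $x\in C$.

**A uniform exponent.** There is an integer $N$ such that
$$X\notin\bigcup_tD_t\quad\Longrightarrow\quad t^{-N}\operatorname{dist}(X,D_t)\to\infty\ \text{ as }t\downarrow0.\tag{7}$$

To prove this, describe the graph of $(X,t)\mapsto\operatorname{dist}(X,D_t)$ by finitely many polynomial sign conditions. For fixed $X$, the graph of $y(t)=\operatorname{dist}(X,D_t)$ has empty interior in the plane. It therefore lies in the zero set of the product of those defining polynomials that do not vanish identically at this $X$. Thus $p(t,y(t))=0$ for a nonzero polynomial $p$ of degree at most some $N_0$ independent of $X$.

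If $X$ lies in no $D_t$, then $y$ is positive and bounded. After dividing $p$ by a power of $y$, we have $p(t,0)\not\equiv0$. The mean value theorem gives
$$y(t)\ge c\,|p(t,0)|\ge c't^{N_0}$$
for small $t$, with $c,c'>0$. Hence (7) holds with $N=N_0+1$.

**The cone.** For $0<s\le1$, define the finite sublinear function
$$\Phi_s(X)=\sup_{s\le t\le1}t^{-N}\operatorname{dist}(X,D_t).$$
Put
$$K=\{X\succeq0:\ \Phi_s(X)+\|X\|\le2\operatorname{tr}X\ \text{ for all }s\in(0,1]\}.$$
This is a closed convex semialgebraic cone. It contains $xx^{\mathsf T}$ for every $x\in C$, and by (7) it is contained in $\bigcup_tD_t$. Therefore $X\mapsto Xu$ maps $K$ onto $C$.

**Its faces.** Let $G$ be a nonempty face of $K$, and take $X\in\operatorname{ri}G$. Choose $s\le\frac12$ with $X\in D_{2s}$. Let
$$J=\{X'\succeq0:\operatorname{ran}X'\subseteq\operatorname{ran}X\}.$$
This is an exposed face of the positive semidefinite cone, and $X\in\operatorname{ri}J$.

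Every $X'\in J$ can be written as $X(I+\Delta)$, where $\Delta=X^\dagger(X'-X)$ and $X^\dagger$ is the pseudoinverse. If $X'$ is close enough to $X$, then
$$X'(u+w)=X\bigl(u+w+\Delta(u+w)\bigr)\in C\qquad(\|w\|\le s).$$
Thus $X'\in D_s$. For such $X'$, membership in $K$ is equivalent to the single inequality
$$\Phi_s(X')+\|X'\|\le2\operatorname{tr}X'.\tag{8}$$

Suppose first that $X=0$ or that (8) is strict at $X$. Then $X\in\operatorname{ri}(K\cap J)$. Hence $G=K\cap J$, which is exposed.

Otherwise, $X\ne0$ and equality holds in (8) at $X$. Let $Y$ be a subgradient of $\Phi_s$ at $X$. By sublinearity, $\langle Y,\cdot\rangle\le\Phi_s$, with equality at $X$. For every $X'\in K$,
$$2\operatorname{tr}X'-\langle Y,X'\rangle-\frac{\langle X,X'\rangle}{\|X\|}\ \ge\ \|X'\|-\frac{\langle X,X'\rangle}{\|X\|}\ \ge\ 0 .$$
The left side is linear in $X'$ and vanishes at $X$. By the equality case of Cauchy–Schwarz, its zero set in $K$ is exactly $\mathbb R_+X$. Since $X\in\operatorname{ri}G$, the face $G$ is this exposed ray. ∎

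## 7. Remaining questions

Theorem A and Scheiderer's planar theorem [23] leave the Helton–Nie conjecture undecided only in dimensions three and four. The arguments here also do not decide whether copositive cones of size at least five have hyperbolic lifts, or whether the dual of every hyperbolicity cone has one.

## References

1. G. Averkov, *Optimal size of linear matrix inequalities in semidefinite approaches to polynomial optimization*, SIAM J. Appl. Algebra Geom. 3 (2019).
2. J. Bochnak, M. Coste and M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.
3. M. Bodirsky, M. Kummer and A. Thom, *Spectrahedral shadows and completely positive maps on real closed fields*, arXiv:2206.06312.
4. Q. Cao and J. Wang, *Hyperbolic polynomial certificates: universality, cubic exactness, and a weak–strong separation*, arXiv:2611.20456.
5. H. Fawzi, *On representing the positive semidefinite cone using the second-order cone*, Math. Program. 175 (2019).
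6. H. Fawzi, *The set of separable states has no finite semidefinite representation except in dimension 3×2*, Comm. Math. Phys. 386 (2021).
7. L. Gårding, *An inequality for hyperbolic polynomials*, J. Math. Mech. 8 (1959).
8. J. Gouveia, P. A. Parrilo and R. R. Thomas, *Lifts of convex sets and cone factorizations*, Math. Oper. Res. 38 (2013).
9. J. W. Helton and J. Nie, *Sufficient and necessary conditions for semidefinite representability of convex hulls and sets*, SIAM J. Optim. 20 (2009).
10. M. Horodecki, P. Horodecki and R. Horodecki, *Separability of mixed states: necessary and sufficient conditions*, Phys. Lett. A 223 (1996).
11. B. F. Lourenço, *Amenable cones: error bounds without constraint qualifications*, Math. Program. 186 (2021).
12. B. F. Lourenço, V. Roshchina and J. Saunderson, *Hyperbolicity cones are amenable*, Math. Program. 204 (2024); arXiv:2102.06359.
13. F. Natterer, *The Mathematics of Computerized Tomography*, SIAM, 2001.
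14. A. Nemirovski, *Advances in convex optimization: conic programming*, Proc. ICM 2006, Vol. I.
15. H. L. B. Ng and J. Saunderson, *Non-negative polynomials without hyperbolic certificates of non-negativity*, arXiv:2508.04027.
16. OpenAI, *Hyperbolicity cones without semidefinite lifts*, preprint, 5 October 2026, github.com/openai/math.
17. G. Pataki, *On the connection of facially exposed and nice cones*, J. Math. Anal. Appl. 400 (2013).
18. V. Roshchina, *Facially exposed cones are not always nice*, SIAM J. Optim. 24 (2014); arXiv:1301.1000.
19. V. Roshchina and L. Tunçel, *Facially dual complete (nice) cones and lexicographic tangents*, SIAM J. Optim. 29 (2019).
20. J. Saunderson, *Limitations on the expressive power of convex cones without long chains of faces*, SIAM J. Optim. 30 (2020).
21. J. Saunderson and V. Chandrasekaran, *Terracini convexity*, Math. Program. 198 (2023).
22. C. Scheiderer, *Spectrahedral shadows*, SIAM J. Appl. Algebra Geom. 2 (2018).
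23. C. Scheiderer, *Semidefinite representation for convex hulls of real algebraic curves*, SIAM J. Appl. Algebra Geom. 2 (2018).
24. T. Tao, *Nonlinear Dispersive Equations: Local and Global Analysis*, AMS, 2006.
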